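\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\title{A local--global principle for zeros of Hecke $L$-functions and the twisted Dedekind conjecture}
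\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\chi$ be a Hecke character of a number field $F$, and let $s_0$ be a point of the critical strip. We prove that the least order of vanishing of $L(s,\chi\circ N_{K/F})$ at $s_0$, taken over all extensions $K/F$ of degree $n$, is attained by infinitely many $S_n$-extensions with any prescribed completions at finitely many places. In every degree, the twisted Dedekind conjecture is therefore equivalent to its special case for $S_n$-extensions of a single local type. We deduce the conjecture for all quintic extensions of totally real fields and all Hecke characters, including those of infinite order.
\end{abstract}

\section{Introduction}

Let $K/F$ be a finite extension of number fields. Dedekind's conjecture predicts that $\zeta_K(s)/\zeta_F(s)$ is entire. This was proved by Aramata \cite{Ar} and Brauer \cite{Br} when $K/F$ is Galois, and by Uchida \cite{Uc} and van der Waall \cite{vdW} when the Galois closure is solvable. More generally, let $\chi$ be a unitary Hecke character of $F$ and put $\chi_K=\chi\circ N_{K/F}$. The \emph{twisted Dedekind conjecture} (see \cite{MR} and \cite[Conjecture~2]{Ya}) asks for the inequality
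\begin{equation}\label{eq:D}
\ord_{s=s_0}L(s,\chi_K)\ \geq\ \ord_{s=s_0}L(s,\chi)\qquad(0<\re s_0<1).
\end{equation}
Non-solvable cases have come from the automorphy of odd icosahedral representations. Calegari \cite{Ca} treats $S_5$-extensions in this way, under the essential hypothesis that complex conjugation has cycle type $(2,2,1)$.

We show that hypotheses of this kind can always be removed, whatever the degree and the base field. A \emph{local specification of degree $n$} is a family $\Sigma=(E_v)_{v\in S}$, where $S$ is a finite set of places of $F$ and $E_v$ is an \'etale $F_v$-algebra of degree $n$. Archimedean places and wildly ramified algebras are allowed. An extension $K/F$ is \emph{of type $\Sigma$} if $K\otimes_FF_v\cong E_v$ for all $v\in S$.

\begin{theorem}\label{thm:main}
Let $F$ be a number field, $\chi$ a unitary Hecke character of $F$, and $0<\re s_0<1$. Let $K/F$ be any field extension of degree $n\geq2$, and $\Sigma$ any local specification of degree $n$. Then there are infinitely many field extensions $K'/F$ of degree $n$ such that:
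\begin{itemize}
\item $K'$ is of type $\Sigma$;
\item the Galois closure of $K'/F$ has group $S_n$;
\item $\ord_{s=s_0}L(s,\chi_{K'})\leq\ord_{s=s_0}L(s,\chi_K)$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:LG}
Fix $F$, $\chi$, $n$ and one local specification $\Sigma$. If \eqref{eq:D} holds for all but finitely many $S_n$-extensions of degree $n$ and type $\Sigma$, then it holds for every extension of $F$ of degree $n$.
\end{corollary}

In degree five there is a local type for which the hypothesis can be checked.

\begin{theorem}\label{thm:quintic}
Let $F$ be totally real, $K/F$ a quintic extension of any signature, and $\chi$ any unitary Hecke character of $F$. Then \eqref{eq:D} holds. If $K/F$ is not Galois, then $L(s,\chi_K)/L(s,\chi)$ is entire.
\end{theorem}

\begin{remark}
We do not prove \eqref{eq:D} in general. For $n\geq6$, and for $n=5$ when $F$ has a complex place, we obtain only the reduction in Corollary~\ref{cor:LG}.

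Proofs of Artin's holomorphy conjecture have recently been announced; see \cite{AH}. We do not use them. Artin's conjecture implies \eqref{eq:D} for $\chi$ of finite order. It does not cover the characters that remain of infinite order after every twist by $|\cdot|^{it}$, and these exist over every $F\neq\mathbb Q$. Theorem~\ref{thm:main} also has content where \eqref{eq:D} is known, since it carries the non-vanishing of $L(s_0,\chi_K)$ from one field to fields of every local type.
\end{remark}

\subsection{Outline of the proof of Theorem~\ref{thm:main}}

The period of the mirabolic Eisenstein series of $\GL_n$ over the torus of $K$ is a multiple of $L(s,\chi_K)$. We restrict Poisson summation on $n\times n$ matrices to elliptic terms and integrate against this series. The result is an identity of the form
\[
\sum_f L(s,\chi_{K_f})\cdot(\text{local integrals of }\Psi)
=\sum_f L(s,\chi_{K_f})\cdot(\text{local integrals of }\wh\Psi).
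\]
Here $f$ runs over the monic irreducible polynomials of degree $n$, and $K_f=F[T]/(f)$. We use the places in $S$ to confine the right side to fields of a chosen type, and one more place to isolate $K$ on the left. If every $L$-function on the right vanished to higher order than $L(s,\chi_K)$, then one of the local integrals on the left would be zero.

The main work is therefore local. Write $A\to E$ if some function whose Fourier transform is supported on matrices of type $E$ has a nonzero integral over an orbit of type $A$. We prove that the resulting directed graph on \'etale algebras is strongly connected (Theorem~\ref{thm:graph}). The proof uses a Parseval formula, valid for $0<\re s<1$, which reverses arrows. We then apply the global identity repeatedly along paths in these graphs.

\begin{remark}
The link between the trace formula and Dedekind's conjecture is due to Jacquet and Zagier \cite{JZ}. It was developed for $\GL_n$ by Yang \cite{Ya} and for the Lie algebra by Cheng \cite{Ch}. Our summation formula is a simple case of the mirabolic trace formula, with only elliptic terms. The use of Poisson summation on a Lie algebra, with support conditions that isolate one orbit, follows Waldspurger \cite{Wa}. For $n=2$, non-vanishing with prescribed local conditions is classical; see \cite{FH}, and \cite{SW} for an approach through toric periods and functional equations. The new ingredient here is Theorem~\ref{thm:graph}.
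\end{remark}

\subsection{Content}

Section~\ref{sec:not} fixes notation. Sections~\ref{sec:orb} and~\ref{sec:type} contain the local theory, and Section~\ref{sec:sum} the summation formula. Theorems~\ref{thm:main} and~\ref{thm:quintic} are proved in Sections~\ref{sec:LG} and~\ref{sec:five}. Three convergence estimates are proved in Appendix~\ref{sec:app}.

\section{Notation}\label{sec:not}

Let $G=\GL_n$, let $\fg$ be the space of $n\times n$ matrices, and let $V$ be the space of row vectors, with basis $e_1,\dots,e_n$. The group $G$ acts on $\fg\times V$ on the right by
\[
(Z,v)g=(g^{-1}Zg,\ vg).
\]
Let $\cP$ be the affine space of monic polynomials of degree $n$, and let $f_Z\in\cP$ be the characteristic polynomial of $Z$. Let $\delta(Z,v)$ be the determinant of the matrix with rows $v,vZ,\dots,vZ^{n-1}$. Then $\delta(zg)=\delta(z)\det g$.

For $f\in\cP$, let $C_f$ be the companion matrix with $e_iC_f=e_{i+1}$ for $i<n$, and put $x_f=(C_f,e_1)$. We have $\delta(x_f)=1$, and
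\begin{equation}\label{eq:iso}
\cP\times G\longrightarrow\{\delta\neq0\},\qquad(f,g)\longmapsto x_fg,
\end{equation}
is an isomorphism of varieties. Indeed, $g$ is recovered as the matrix with rows $vZ^i$.

In Sections~\ref{sec:orb} and~\ref{sec:type} and in the appendix, $k$ is a local field of characteristic zero, with normalized absolute value $|\cdot|$ and a nontrivial additive character $\psi$. There we identify varieties with their $k$-points. Schwartz function means Schwartz--Bruhat function. The Fourier transform is taken in the matrix variable only, with the self-dual measure:
\[
\wh\Psi(Y,v)=\int_\fg\Psi(Z,v)\psi(\tr YZ)\,dZ.
\]
It commutes with the action of $G$. Its inverse is written $\Psi\mapsto\Psi^\vee$.

A \emph{type} is an isomorphism class of \'etale $k$-algebras of degree $n$. There are finitely many types. A polynomial $f$ has type $A$ if $k[T]/(f)\cong A$. These polynomials form a nonempty open set $\cP_A$, and we put $\fg_A=\{Z:f_Z\in\cP_A\}$. A function is \emph{supported over $A$} if it lies in $C_c^\infty(\fg_A\times V)$.

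Finally, $\mu$ denotes a quasi-character of $k^\times$ with $|\mu|=|\cdot|^\sigma$ and $0<\sigma<1$. The quasi-character $\mu^*=\mu^{-1}|\cdot|$ satisfies the same condition.

\section{Mirabolic orbital integrals}\label{sec:orb}

\subsection{Definition and convergence}

For a Schwartz function $\Psi$ on $\fg\times V$ and a separable $f\in\cP$, put
\[
O_\mu(f,\Psi)=\int_G\Psi(x_fg)\,\mu(\det g)\,dg.
\]

\begin{lemma}\label{lem:conv}
This integral converges absolutely. It is continuous in $f$ and in $\Psi$, and $O_{\mu|\cdot|^s}(f,\Psi)$ is holomorphic near $s=0$.
\end{lemma}

\begin{proof}
Let $f$ have type $A$. Identify $V$ with $A$, so that $A\subset\fg$, and let $\theta\in A$ have characteristic polynomial $f$. Integrate first over the centralizer $A^\times$. The substitution $v=tg$, with $t\in A^\times$, shows that $O_\mu(f,\Psi)$ is a constant multiple of
\[
|\delta(\theta,1)|\int_{A^\times\backslash G}\int_V\Psi(g^{-1}\theta g,v)\,
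\frac{\mu(\delta(g^{-1}\theta g,v))}{|\delta(g^{-1}\theta g,v)|}\,dv\,dg.
\]
By Lemma~\ref{lem:A1}, the inner integral of the absolute value is rapidly decreasing in $g^{-1}\theta g$. The outer integral is over a regular semisimple orbit, so it converges. These bounds are locally uniform in $\theta$ and in $\sigma>0$, and the assertions follow.
\end{proof}

If $z=(Z,v)$ with $\delta(z)\neq0$ and $f_Z$ separable, then \eqref{eq:iso} gives
\begin{equation}\label{eq:shift}
\int_G\Psi(zg)\mu(\det g)\,dg=\mu(\delta(z))^{-1}O_\mu(f_Z,\Psi).
\end{equation}
The Jacobian of \eqref{eq:iso} vanishes nowhere, so it is independent of $f$. In the local sections we may therefore normalize $df$ so that $dz=|\det g|\,df\,dg$. For $h\in C_c(\cP_A)$ we get
\begin{equation}\label{eq:avg}
\int_\cP h(f)O_\mu(f,\Psi)\,df=\int_{\fg\times V}\Psi(Z,v)\,h(f_Z)\,\frac{\mu(\delta(Z,v))}{|\delta(Z,v)|}\,dZ\,dv.
\end{equation}

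\begin{remark}\label{rem:bump}
Every $h\in C_c^\infty(\cP_A)$ equals $O_\mu(\cdot,\Psi)$ for some $\Psi$ supported over $A$ and inside $\{\delta\ne0\}$. Take $\Psi(x_fg)=h(f)b(g)$, where $b\in C_c^\infty(G)$ and $\int b(g)\mu(\det g)\,dg=1$.
\end{remark}

\subsection{Parseval formula}

\begin{proposition}\label{prop:pars}
For all Schwartz functions $\Psi$ and $\Psi'$,
\[
\int_\cP O_\mu(f,\Psi)\,O_{\mu^*}(f,\Psi')\,df
=\int_\cP O_\mu(f,\wh\Psi)\,O_{\mu^*}(f,\Psi'^{\vee})\,df.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:A2}, the double integral
\[
\int_G\mu(\det g)\int_{\fg\times V}\Psi(zg)\Psi'(z)\,dz\,dg
\]
converges absolutely. Writing $z=x_fg'$ shows that it equals the left side. By Fourier inversion, the inner integral is unchanged when $(\Psi,\Psi')$ is replaced by $(\wh\Psi,\Psi'^\vee)$.
\end{proof}

\section{Fourier transform and change of type}\label{sec:type}

\begin{definition}
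For types $A$ and $E$, write $A\xrightarrow{\mu}E$ if there is a Schwartz function $\Psi$ such that $\wh\Psi$ is supported over $E$ and $O_\mu(f,\Psi)\neq0$ for some $f\in\cP_A$.
\end{definition}

By Lemma~\ref{lem:conv}, the integral is then nonzero on an open subset of $\cP_A$. Since sums of products are dense in $C_c^\infty(\fg_E\times V)$, we may also take $\Psi$ of the form $\varphi(Z)\Phi(v)$.

\begin{theorem}\label{thm:graph}
For every sufficiently large $N$, and any types $A$ and $E$, there is a chain
\[
A=A_0\xrightarrow{\mu}A_1\xrightarrow{\mu}\cdots\xrightarrow{\mu}A_N=E.
\]
\end{theorem}

The proof is given after the next three lemmas.

\subsection{Reversing an arrow}

\begin{lemma}\label{lem:dual}
If $A\xrightarrow{\mu}E$, then $E\xrightarrow{\mu^*}A$.
\end{lemma}

\begin{proof}
Let $\Psi$ be as in the definition. By Remark~\ref{rem:bump}, there is a $\Psi'$ supported over $A$ for which the left side of Proposition~\ref{prop:pars} is nonzero. On the right side, $O_\mu(\cdot,\wh\Psi)$ vanishes outside $\cP_E$. Hence $O_{\mu^*}(f,\Psi'^\vee)\neq0$ for some $f\in\cP_E$. The Fourier transform of $\Psi'^\vee$ is $\Psi'$, which is supported over $A$.
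\end{proof}

\subsection{Adding a rational root}

For $n\geq2$ we use blocks of sizes $1$ and $n-1$:
\[
Z=\begin{pmatrix}a&r\\c&Z'\end{pmatrix},\qquad v=(v_1,v').
\]

\begin{lemma}\label{lem:add}
If $A'\xrightarrow{\mu}E'$ in degree $n-1$, then $k\times A'\xrightarrow{\mu}k\times E'$.
\end{lemma}

\begin{proof}
Choose $\Psi'$ with $\wh{\Psi'}$ supported over $E'$, and $h\in C_c(\cP_{A'})$ with $\int h\,O_\mu(\cdot,\Psi')\neq0$. Put
\[
\Psi(Z,v)=\alpha(a)\,\beta(r,c)\,\gamma(v_1)\,\Psi'(Z',v'),
\]
with Schwartz functions $\alpha,\beta,\gamma$ chosen as follows.
\begin{itemize}
\item $\wh\alpha\ne0$ has compact support, disjoint from the eigenvalues of the matrices in the support of $\wh{\Psi'}$.
\item $\wh\beta$ is supported near $0$, and $\int\beta\neq0$.
\item $\gamma\in C_c^\infty(k^\times)$, and $\int\gamma(x)\mu(x)|x|^{-1}dx\neq0$.
\end{itemize}
The set $\fg_{k\times E'}$ is open, so $\wh\Psi$ is supported over $k\times E'$ when the support of $\wh\beta$ is small enough. Put $P=\diag(1,0,\dots,0)$ and $\Psi_t(Z,v)=\Psi(Z-tP,v)$. Then $\wh{\Psi_t}$ has the same support as $\wh\Psi$.

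Choose $h_1\in C_c(k)$ with $\int h_1\alpha\neq0$, and put
\[
H_t(f)=\sum_{x\in k,\ f(x)=0}h_1(x-t)\,h\big(f/(T-x)\big).
\]
For large $|t|$, these functions are uniformly bounded and lie in $C_c(\cP_{k\times A'})$. On the support of $H_t$ we have $|\disc f|\gg|t|^{2(n-1)}$.

Fix $Z$ with $f_{Z'}$ separable, and let $|t|\to\infty$. The matrix $Z+tP$ has one eigenvalue $t+a+o(1)$ in $k$, and its other eigenvalues tend to those of $Z'$. Its eigenvectors tend to the first basis vector and to the eigenvectors of $Z'$. In an eigenbasis, $\delta$ is a Vandermonde determinant times the product of the coordinates of $v$. Hence
\[
H_t(f_{Z+tP})\longrightarrow h_1(a)h(f_{Z'}),\qquad
\delta_t(Z,v):=t^{1-n}\delta(Z+tP,v)\longrightarrow\pm v_1\delta(Z',v'),
\]
with a sign depending only on $n$. In particular, the polynomial $\delta(Z+tP,v)$ has degree $n-1$ in $t$. So the coefficients of $\delta_t(Z,\cdot)$ are bounded polynomially in $Z$, uniformly for $|t|\geq1$.

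Consider the functions
\[
Q_t(Z,v)=H_t(f_{Z+tP})\,\mu(\delta_t(Z,v))\,|\delta_t(Z,v)|^{-1}.
\]
Take $0<\sigma'<\sigma$ and $p=(1-\sigma')/(1-\sigma)>1$. Where $H_t(f_{Z+tP})\neq0$, Lemma~\ref{lem:A1} and the discriminant bound give
\[
\int_{\|v\|\leq1}|\delta_t(Z,v)|^{\sigma'-1}dv\ll\|\delta_t(Z,\cdot)\|^{\sigma'},
\]
because the powers of $|t|$ cancel. By homogeneity in $v$, the $Q_t$ are bounded in $L^p$ of the finite measure $|\Psi|\,dZ\,dv$. Vitali's convergence theorem now shows that $\int\Psi Q_t$ tends to
\[
\mu(\pm1)\cdot\int h_1\alpha\cdot\int\beta\cdot\int\gamma(x)\frac{\mu(x)}{|x|}dx\cdot\int h\,O_\mu(\cdot,\Psi')\ \neq\ 0.
\]
By \eqref{eq:avg}, $\int H_t\,O_\mu(\cdot,\Psi_t)$ is a nonzero multiple of $\int\Psi Q_t$. It is therefore nonzero for large $|t|$.
\end{proof}

\subsection{Producing a rational root}

\begin{lemma}\label{lem:root}
Let $n\geq2$. For every type $A$ there is a type $E'$ of degree $n-1$ with $k\times E'\xrightarrow{\mu}A$.
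\end{lemma}

\begin{proof}
Choose $Z_0\in\fg_A$ such that $\delta(Z_0,e_1)\neq0$ and the column $c_0$ is cyclic for $Z_0'$. Both are nonempty Zariski open conditions, so this is possible. We have
\[
f_Z=f_{Z'}\cdot\big(T-a-r(T-Z')^{-1}c\big).
\]
When $c$ is cyclic for $Z'$, the linear map $r\mapsto r(T-Z')^{-1}c$ is injective. Consequently, if $(a,c,Z')$ is close to $(a_0,c_0,Z_0')$ and $f_Z$ is close to $f_{Z_0}$, then $Z$ is close to $Z_0$.

Let $\eta(a,c,Z')\geq0$ and $h\geq0$ be smooth bump functions at $(a_0,c_0,Z_0')$ and at $f_{Z_0}$. Regard $\eta$ as a function on $\fg$ that is independent of $r$. If the supports are small, then $\eta(Z)h(f_Z)$ is supported near $Z_0$, and
\[
I:=\int_\fg\eta(Z)\,h(f_Z)\,\mu(\delta(Z,e_1))^{-1}\,dZ\neq0.
\]
Take $\Psi$ as in Remark~\ref{rem:bump}, with $O_\mu(\cdot,\Psi)=h$. By \eqref{eq:shift},
\[
I=\int_G\mu(\det g)\int_\fg\eta(Z)\,\Psi\big((Z,e_1)g\big)\,dZ\,dg,
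\]
and the integrand has compact support.

Let $\fp$ be the space of matrices $Y=\left(\begin{smallmatrix}y&\rho\\0&Y'\end{smallmatrix}\right)$. For $Y\in\fp$ we have $\tr YZ=ya+\rho c+\tr Y'Z'$. Hence there is a Schwartz function $\xi$ on $\fp$ with $\eta(Z)=\int_\fp\xi(Y)\psi(\tr YZ)\,dY$. This gives
\[
I=\int_G\mu(\det g)\int_\fp\xi(Y)\,\wh\Psi\big((Y,e_1)g\big)\,dY\,dg.
\]
By Lemma~\ref{lem:A3}, we may interchange these integrals. For almost all $Y\in\fp$, the polynomial $f_Y$ is separable and $\delta(Y,e_1)=\delta(Y',\rho)\neq0$. So \eqref{eq:shift} yields
\[
0\neq I=\int_\fp\xi(Y)\,\mu(\delta(Y,e_1))^{-1}\,O_\mu(f_Y,\wh\Psi)\,dY.
\]
Each $f_Y$ has the root $y\in k$. Thus $O_\mu(\cdot,\wh\Psi)$ is nonzero on some type $k\times E'$. The Fourier transform of $\wh\Psi$ is $\Psi(-Z,v)$, which is supported over $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
We show by induction on $n$ that the graph is strongly connected and has a loop at $k^n$. The theorem follows, because a path through $k^n$ can be lengthened at will.

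For $n=1$ the claim is clear. For $n\geq2$, Lemma~\ref{lem:add} gives the loop, and shows that any two types with a factor $k$ are joined by a path. By Lemma~\ref{lem:root}, every type $A$ receives an arrow from such a type. Applying Lemma~\ref{lem:root} to $\mu^*$, and then Lemma~\ref{lem:dual}, shows that $A$ also sends an arrow to such a type.
\end{proof}

\subsection{From the split algebra to a field}

To keep the global sums elliptic, we need one arrow with both ends specified.

\begin{lemma}\label{lem:ram}
Let $k$ be non-archimedean, with ring of integers $\cO$ and residue field $\mathbb F_q$. Suppose that $q\geq n$ and that $\psi$ and $\mu$ are unramified. Then $k^n\xrightarrow{\mu}A$ for every totally ramified field extension $A/k$ of degree $n$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:dual}, it suffices to prove $A\xrightarrow{\mu}k^n$ for every unramified $\mu$. Let $\varpi$ be a uniformizer, and let $D\in\fg(\cO)$ be diagonal with distinct entries modulo $\varpi$. Put
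\[
\Psi(Z,v)=\psi(\varpi^{-1}\tr DZ)\,1_{\fg(\cO)}(Z)\,1_{\cO^n}(v).
\]
In the matrix variable, $\wh\Psi$ is supported on $-\varpi^{-1}D+\fg(\cO)$. By Hensel's lemma it is supported over $k^n$.

Let $f$ be an Eisenstein polynomial defining $A$. The $C_f$-stable lattices are the fractional ideals of $A$. Hence $x_fg$ is integral exactly when $g\in C_f^{\,j}G(\cO)$ for some $j\geq0$, and
\[
O_\mu(f,\Psi)=\frac1{1-\mu(\varpi)}\int_{G(\cO)}\psi\big(\varpi^{-1}\tr(\kappa D\kappa^{-1}C_f)\big)\,d\kappa.
\]
The integral is a positive multiple of a sum over $G(\mathbb F_q)$. Let $B$ be the upper triangular subgroup. As $b$ runs over $B$, the matrix $bDb^{-1}-D$ runs uniformly over the strictly upper triangular matrices. So the sum over a coset $\kappa B$ vanishes unless $\kappa^{-1}C_f\kappa$ is upper triangular modulo $\varpi$. The reduction of $C_f$ is regular nilpotent, so exactly one coset has this property, and it contributes $|B|$. Thus $O_\mu(f,\Psi)\neq0$.
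\end{proof}

\section{The summation formula}\label{sec:sum}

Let $\bA$ be the adele ring of $F$, and fix a nontrivial character $\psi$ of $\bA/F$. Let $\varphi=\otimes\varphi_v$ and $\Phi=\otimes\Phi_v$ be Schwartz functions on $\fg(\bA)$ and $\bA^n$. Call $\varphi$ \emph{elliptic} if every $Z\in\fg(F)$ that has a $G(\bA)$-conjugate in the support of $\varphi$ has irreducible characteristic polynomial. For irreducible $f\in\cP(F)$, put
\[
\theta_f(g,\varphi)=\sum_{Z\in\fg(F),\ f_Z=f}\varphi(g^{-1}Zg).
\]

\begin{lemma}\label{lem:decay}
The function $\sum_f|\theta_f(g,\varphi)|$, summed over irreducible $f$, is rapidly decreasing on $\bA^\times G(F)\backslash G(\bA)$.
\end{lemma}

\begin{proof}
On a Siegel set, write $g=a\kappa$ with $\kappa$ in a compact set and $a=\diag(a_1,\dots,a_n)$ positive real, where $a_m/a_{m+1}\gg1$. The matrices $Z$ that contribute lie in a fixed lattice. If $f_Z$ is irreducible, then for each $m<n$ some entry $Z_{ij}$ with $i>m\geq j$ is nonzero. Hence $\|a^{-1}Za\|\gg\max_m a_m/a_{m+1}$. The rapid decay of $\varphi$ at the archimedean places now gives the result.
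\end{proof}

For $\re s>1$, the mirabolic Eisenstein series is
\[
\mathcal E(g,s)=\chi(\det g)|\det g|^s\int_{F^\times\backslash\bA^\times}\sum_{0\neq x\in F^n}\Phi(txg)\,\chi(t)^n|t|^{ns}\,d^\times t.
\]
It continues meromorphically, with poles only on the lines $\re s=0$ and $\re s=1$. Away from the poles it has moderate growth in $g$, locally uniformly in $s$ \cite[\S4]{JS}. Put
\[
J_f(s,\varphi)=\int_{\bA^\times G(F)\backslash G(\bA)}\theta_f(g,\varphi)\,\mathcal E(g,s)\,dg.
\]
By Lemma~\ref{lem:decay}, the series $\sum_f|J_f(s,\varphi)|$ converges locally uniformly in the strip $0<\re s<1$.

From now on, fix $s_0$ in this strip, and write
\[
\mu_v=\chi_v|\cdot|_v^{s_0},\qquad m(K)=\ord_{s=s_0}L(s,\chi_K).
\]

\begin{proposition}\label{prop:sum}
\begin{enumerate}
\item We have $\ord_{s_0}J_f(s,\varphi)\geq m(K_f)$. Equality holds if $O_{\mu_v}(f,\varphi_v\otimes\Phi_v)\neq0$ for all $v$.
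\item If $\varphi$ and $\wh\varphi$ are both elliptic, then $\sum_fJ_f(s,\varphi)=\sum_fJ_f(s,\wh\varphi)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $f$ is irreducible, the rational pairs $(Z,x)$ with $f_Z=f$ and $x\neq0$ form one free $G(F)$-orbit, that of $x_f$. For $\re s>1$, unfolding gives, up to a constant depending on the measures,
\[
J_f(s,\varphi)=\prod_vO_{\chi_v|\cdot|^s}(f,\varphi_v\otimes\Phi_v).
\]
Here $G(\cO_v)$ has volume one at finite places. For almost all $v$, the order $\cO_v[T]/(f)$ is maximal and the local integral is a sum over its fractional ideals containing $1$. This sum is the Euler factor of $L(s,\chi_{K_f})$ at $v$. The remaining local integrals are holomorphic for $\re s>0$, by the proof of Lemma~\ref{lem:conv}. The omitted Euler factors have neither zeros nor poles there. This proves (1).

For (2), Poisson summation on $\fg(F)$ gives $\sum_f\theta_f(g,\varphi)=\sum_f\theta_f(g,\wh\varphi)$. Integrate this identity against $\mathcal E(g,s)$.
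\end{proof}

\section{The local--global principle}\label{sec:LG}

We write $K_v=K\otimes_FF_v$.

\begin{proposition}\label{prop:step}
Let $S\subset S'$ be finite sets of places, and let $K/F$ be a field extension of degree $n\ge2$. Suppose that $K_v\xrightarrow{\mu_v}E_v$ for all $v\in S$, and that one of the following holds:
\begin{enumerate}
\item[(a)] $K_u$ is a field for some finite place $u\notin S'$;
\item[(b)] $S$ is empty.
\end{enumerate}
Then there is a field extension $K'/F$ of degree $n$ such that $m(K')\leq m(K)$, $K'_v\cong E_v$ for all $v\in S$, and $K'$ satisfies {\rm(a)}.
\end{proposition}

\begin{proof}
Choose a finite place $w\notin S'$ that splits completely in $K$ and satisfies the hypotheses of Lemma~\ref{lem:ram}. Let $E_w$ be a totally ramified field extension of $F_w$ of degree $n$, so that $K_w\xrightarrow{\mu_w}E_w$. In case (b), let $u\neq w$ be any finite place. In case (a), $u\ne w$ holds automatically.

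For $v\in S\cup\{w\}$, choose $\varphi_v\otimes\Phi_v$ realizing the arrow $K_v\to E_v$. Its orbital integral is nonzero at the characteristic polynomials of a nonempty open set of generators of $K_v$. By weak approximation in $K$, there is a generator of $K/F$ whose minimal polynomial $f_0$ satisfies
\begin{equation}\label{eq:nz}
O_{\mu_v}(f_0,\varphi_v\otimes\Phi_v)\neq0
\end{equation}
for all $v\in S\cup\{w\}$.

Now consider the places outside $S\cup\{w\}$. At $u$, at the archimedean places, and wherever $\chi$ is ramified or $f_0$ fails to be integral with unit discriminant, take bump functions supported close to $x_{f_0}$. In case (a), require also that $\varphi_u$ be supported in $\fg_{K_u}$. Everywhere else, take the characteristic functions of the integral points. Then \eqref{eq:nz} holds for all $v$, so
\[
\ord_{s_0}J_{f_0}(s,\varphi)=m(K).
\]

For a compact open neighborhood $U$ of $f_0$ in $\cP(F_u)$, let $\varphi_U$ be obtained from $\varphi$ by multiplying $\varphi_u(Z)$ by $1_U(f_Z)$. The function $\wh{\varphi_U}$ is elliptic because of its component at $w$. The function $\varphi_U$ is elliptic for small $U$. In case (a), this is ensured by its component at $u$. In case (b), $\varphi$ has compact support, so only finitely many rational characteristic polynomials occur, and a small $U$ excludes all but $f_0$. Proposition~\ref{prop:sum}(2) gives
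\begin{equation}\label{eq:U}
\sum_{f\in U}J_f(s,\varphi)=\sum_fJ_f(s,\wh{\varphi_U}).
\end{equation}

Every nonzero term on the right comes from a field $K_f$ with $(K_f)_v\cong E_v$ for all $v\in S\cup\{w\}$. Suppose that all such fields had $m(K_f)>m(K)$. Then the left side of \eqref{eq:U} would vanish at $s_0$ to order greater than $m(K)$, for every small $U$. As $U$ shrinks to $f_0$, the left side converges to $J_{f_0}(s,\varphi)$, uniformly near $s_0$. The limit would also vanish to order greater than $m(K)$, a contradiction.

So one of these fields $K'$ has $m(K')\leq m(K)$. It satisfies (a) at the place $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Add two finite places to $S$, and prescribe there the unramified algebras with residue degrees $(n-1,1)$ and $(2,1,\dots,1)$. A transitive subgroup of $S_n$ that contains an $(n-1)$-cycle and a transposition is $S_n$. Hence every field of the enlarged type has group $S_n$.

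Given finitely many extensions of degree $n$, we may also add a place that splits completely in all of them, and prescribe a field there. This excludes those extensions. It therefore suffices to find one $K'$ of type $\Sigma$ with $m(K')\leq m(K)$, for arbitrary $\Sigma$.

Apply Proposition~\ref{prop:step}(b), with the set of places of $\Sigma$ in the role of $S'$. We obtain a field $K_0$ that satisfies (a) and has $m(K_0)\leq m(K)$. By Theorem~\ref{thm:graph}, there is one integer $N$ such that, for every $v\in S$, a path of length $N$ leads from $(K_0)_v$ to $E_v$. Applying Proposition~\ref{prop:step}(a) along these paths gives fields $K_1,\dots,K_N$ with
\[
m(K_N)\leq\cdots\leq m(K_0)\leq m(K),
\]
and $K_N$ is of type $\Sigma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:LG}]
Given $K$ and $s_0$, choose $K'$ as in Theorem~\ref{thm:main}, outside the finite exceptional set. Then $m(K)\geq m(K')\geq m(F)$.
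\end{proof}

\section{Quintic extensions}\label{sec:five}

We use the following two results.

\begin{theorem}[Pilloni--Stroh \cite{PS}]\label{thm:PS}
Let $M$ be totally real. Every irreducible, totally odd, two-dimensional Artin representation $\varrho$ of $M$ is attached to a cuspidal automorphic representation of $\GL_2(\bA_M)$.
\end{theorem}

\begin{theorem}[Ramakrishnan {\cite[Theorem~D]{Ra}}]\label{thm:Asai}
Let $M/F$ be quadratic, and let $\pi$ be a cuspidal automorphic representation of $\GL_2(\bA_M)$. There is an isobaric automorphic representation of $\GL_4(\bA_F)$ whose parameter at almost every place is the Asai representation (tensor induction) of the parameter of $\pi$.
\end{theorem}

The next lemma is Calegari's argument \cite[\S\S2--3]{Ca}, with Theorem~\ref{thm:PS} as the modularity input.

\begin{lemma}\label{lem:odd}
Let $F$ be totally real. Let $K/F$ be a quintic $S_5$-extension with $K_v\cong\bR\times\bC\times\bC$ for all $v\mid\infty$. Then \eqref{eq:D} holds for every $\chi$.
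\end{lemma}

\begin{proof}
Let $\rho_4$ be the standard representation of $S_5$, so that
\[
L(s,\chi_K)=L(s,\chi)\,L(s,\rho_4\otimes\chi).
\]
Let $M/F$ be the quadratic subfield of the Galois closure. Every complex conjugation has cycle type $(2,2,1)$, so $M$ is totally real. By Tate's lifting theorem \cite[\S6]{Se}, an embedding $A_5\subset\PGL_2(\bC)$ lifts to an Artin representation $\varrho$ of $M$. It is totally odd, because complex conjugations have projective order two.

Conjugation by an odd permutation interchanges the two projective representations of $A_5$ of dimension two. Their tensor product is the projectivization of $\rho_4|_{A_5}$. Thus the Asai representation of $\varrho$ and $\rho_4$ agree projectively over $M$. The centralizer of this copy of $A_5$ in $\PGL_4(\bC)$ is trivial, since $A_5$ is perfect and acts irreducibly. So they agree projectively over $F$, and differ by a character of finite order.

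By Theorems~\ref{thm:PS} and~\ref{thm:Asai}, $L(s,\rho_4\otimes\chi)$ agrees, up to finitely many Euler factors, with the standard $L$-function of an isobaric representation of $\GL_4(\bA_F)$. Almost all its Satake parameters have modulus one, so its cuspidal constituents are unitary. By \cite{GJ}, their partial $L$-functions are holomorphic for $0<\re s<1$. The omitted Euler factors of $L(s,\rho_4\otimes\chi)$ are holomorphic there too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quintic}]
Lemma~\ref{lem:odd} and Corollary~\ref{cor:LG} give \eqref{eq:D} for every quintic extension of $F$.

Suppose that $K/F$ is not Galois. Then it has no nontrivial abelian subextension. By class field theory, $\chi_K$ is a power of the idele norm only if $\chi$ is. Since $L(s,\chi)$ has no zeros in $\re s\geq1$, the quotient $L(s,\chi_K)/L(s,\chi)$ is holomorphic for $\re s>0$.

This quotient is the $L$-function of the unitary Weil group representation $\rho_4\otimes\chi$. Its archimedean factor is holomorphic for $\re s>0$ and has no zeros. So the completed quotient is holomorphic for $\re s>0$, and the same holds with $\chi^{-1}$ in place of $\chi$. By the functional equation, the completed quotient is entire. Dividing by the archimedean factor finishes the proof.
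\end{proof}

\appendix
\section{Convergence estimates}\label{sec:app}

Fix a norm on $V$. For a polynomial $Q$ on $V$, let $\|Q\|$ be the supremum of $|Q|$ on the unit ball.

\begin{lemma}\label{lem:A1}
Let $\sigma>0$. Uniformly for $Z$ with $f_Z$ separable,
\[
\int_{\|v\|\leq1}|\delta(Z,v)|^{\sigma-1}\,dv\ll|\disc f_Z|^{-1/2}\,\|\delta(Z,\cdot)\|^\sigma.
\]
\end{lemma}

\begin{proof}
There are finitely many types, so we may fix the type $A=\prod A_i$ of $Z$, where the $A_i$ are fields, and fix a basis of $A$. Choose a linear isomorphism $\iota:V\to A$ that carries $Z$ to multiplication by a generator. Then
\[
\delta(Z,v)=\lambda\prod_iN_{A_i/k}(\iota_iv),\qquad|\lambda|\,|\det\iota|\asymp|\disc f_Z|^{1/2}.
\]
Put $R_i=\|N_{A_i/k}\circ\iota_i\|$. The image of the unit ball lies in $\prod_i\{|N_{A_i/k}|\leq R_i\}$. So the integral is
\[
\ll|\lambda|^{\sigma-1}|\det\iota|^{-1}\prod_iR_i^\sigma.
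\]
On polynomials of bounded degree, $\|\cdot\|$ is multiplicative up to constants, by compactness. Hence $|\lambda|\prod R_i\ll\|\delta(Z,\cdot)\|$, and the bound follows.
\end{proof}

Put $\omega(x)=\max(1,|x|)^{-2}$. A Schwartz function and its translates under a compact linear group are bounded by a fixed multiple of the product of $\omega$ over all coordinates. Uniformly in $b$,
\begin{equation}\label{eq:omega}
\int_k\omega(x)\,\omega(\lambda x+b)\,dx\ll\min(1,|\lambda|^{-1}).
\end{equation}
In the Cartan decomposition $g=\kappa_1a\kappa_2$, with $a=\diag(a_i)$, the Haar density is $\ll\Delta(a)$, where
\[
\Delta(a)=\prod_{i<j}\max(|a_i/a_j|,|a_j/a_i|).
\]
By \eqref{eq:omega},
\begin{equation}\label{eq:cancel}
\prod_{i\neq j}\int_k\omega(x)\,\omega(xa_j/a_i)\,dx\ll\Delta(a)^{-1}.
\end{equation}

\begin{lemma}\label{lem:A2}
For $0<\sigma<1$ and Schwartz functions $\Psi,\Psi'$ on $\fg\times V$,
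\[
\int_G\int_{\fg\times V}|\Psi(zg)\Psi'(z)|\,|\det g|^\sigma\,dz\,dg<\infty.
\]
\end{lemma}

\begin{proof}
Use the Cartan decomposition and absorb $\kappa_1,\kappa_2$ into the two functions. By \eqref{eq:cancel}, integration over the off-diagonal matrix entries cancels the Haar density. The diagonal entries contribute a constant. After integrating over $V$ by \eqref{eq:omega}, we are left with
\[
\Big(\int_{k^\times}|a|^\sigma\min(1,|a|^{-1})\,d^\times a\Big)^n<\infty.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:A3}
Let $\fp$ be as in the proof of Lemma~\ref{lem:root}. For $0<\sigma<1$ and Schwartz functions $\xi$ on $\fp$ and $\Psi$ on $\fg\times V$,
\[
\int_G\int_\fp\big|\xi(Y)\,\Psi\big((Y,e_1)g\big)\big|\,|\det g|^\sigma\,dY\,dg<\infty.
\]
\end{lemma}

\begin{proof}
Use the Iwasawa decomposition
\[
g=p\kappa,\qquad p=\begin{pmatrix}t&x\\0&g'\end{pmatrix},\qquad dg=|t|^{1-n}\,d^\times t\,dx\,dg'\,d\kappa,
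\]
and the Cartan decomposition of $g'\in\GL_{n-1}$. After absorbing the compact factors, we may take $g'=a$ diagonal, with density $\Delta(a)$. For $Y=\left(\begin{smallmatrix}y&\rho\\0&Y'\end{smallmatrix}\right)$ we have $e_1p=(t,x)$ and
\[
p^{-1}Yp=\begin{pmatrix}y&t^{-1}(yx+\rho a-xa^{-1}Y'a)\\0&a^{-1}Y'a\end{pmatrix}.
\]
The $i$-th entry of the upper right block is $t^{-1}(a_i\rho_i-x_iY'_{ii}+b_i)$, where $b_i$ involves neither $\rho$ nor the diagonal of $Y'$. By \eqref{eq:omega}, integration over $\rho_i$ and $Y'_{ii}$ contributes
\[
\ll\frac{|t|}{\max(|x_i|,|a_i|)}.
\]
Integration over the off-diagonal entries of $Y'$ then cancels $\Delta(a)$, by \eqref{eq:cancel}, and $y$ contributes a constant. The $n-1$ factors $|t|$ cancel $|t|^{1-n}$. What remains is
\[
\int_{k^\times}|t|^\sigma\omega(t)\,d^\times t\cdot
\Big(\int_k\omega(x)\int_{k^\times}\frac{|a|^\sigma\,d^\times a}{\max(|x|,|a|)}\,dx\Big)^{n-1}.
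\]
The innermost integral is a constant multiple of $|x|^{\sigma-1}$, so this expression is finite.
\end{proof}

\end{document}
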